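\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\SL}{\operatorname{SL}}
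\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A criterion for measure rigidity]{A criterion for measure rigidity of solvable group actions in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all one parameter $\R$-diagonalizable subgroups $S$ of $\SL_n(\R)$ with the following property: whenever $S$ normalizes a nontrivial group $F$ generated by one parameter unipotent subgroups, every $SF$ invariant and ergodic probability measure on $\SL_n(\R)/\SL_n(\Z)$ is homogeneous. The property holds if and only if no proper subsum of the weights of $S$ vanishes and the weights cannot be arranged into addition tables of a common size $p\times q$ with $p,q\ge 2$. Einsiedler and Shi had proved it when one weight is negative and the others are positive. We also give a necessary and sufficient condition for an individual pair $(S,F)$. This condition is arithmetic, and we show that no semialgebraic condition can replace it.
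\end{abstract}

\maketitle

\section{introduction}\label{sec;intro}

Fix $n\ge 2$ and write $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$, $X=G/\Gamma$. Let $A\neq 0$ be an $\R$-diagonalizable matrix of trace zero and let $S=\{a_t=\exp (tA):t\in\R\}$. Throughout, $F$ is a \emph{nontrivial} subgroup of $G$ which is generated by one parameter unipotent subgroups and normalized by $S$. A probability measure on $X$ is homogeneous if it is the invariant measure on a closed orbit of a closed subgroup of $G$. We call the pair $(S,F)$ \emph{rigid} if every $SF$ invariant and ergodic probability measure on $X$ is homogeneous. Our purpose is to decide when this happens.

Building on Ratner's theorem \cite{r91}, Margulis--Tomanov \cite{mt96} and Mozes \cite{m95} proved rigidity when $SF$ is epimorphic in a group generated by one parameter unipotent subgroups. For $n=3$, Shi and Weiss \cite{sw} proved unique ergodicity when $F$ is one dimensional, $SF$ is nonabelian and $S$ fixes no nonzero vector. They also gave examples of pairs which are not rigid. For general $n$, Einsiedler and Shi \cite{es} proved that $(S,F)$ is rigid for every $F$ provided that $S$ is \emph{simple}, that is, up to the sign of $A$, one eigenvalue of $A$ is negative and the other $n-1$ are positive. Their theorem was recently applied by Shah and Yang \cite{sy} to Birkhoff genericity on affine subspaces. To our knowledge it is the strongest earlier result on the question.

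The eigenvalues $w_1,\ldots,w_n$ of $A$, listed with multiplicity, are called the \emph{weights} of $S$. They have a \emph{vanishing subsum} if $\sum_{i\in I}w_i=0$ for some nonempty proper subset $I$ of $\{1,\ldots,n\}$. They are \emph{decomposable} if $n=pqr$ for integers $p,q\ge 2$ and $r\ge 1$, and there are real numbers $\alpha_{ki},\beta_{kj}$ such that the weights are, up to order,
\begin{equation}\label{eq;table}
\alpha_{ki}+\beta_{kj}\qquad (1\le k\le r,\ 1\le i\le p,\ 1\le j\le q).
\end{equation}
In other words, the weights fill $r$ addition tables of size $p\times q$. Our first result describes the exact range of validity of the theorem of Einsiedler and Shi.

\begin{thm}\label{thm;main}
The following are equivalent.
\begin{enumerate}
\item The pair $(S,F)$ is rigid for every $F$.
\item The pair $(S,F)$ is rigid for every one parameter unipotent group $F$ which is normalized but not centralized by $S$.
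\item The weights of $S$ have no vanishing subsum and are not decomposable.
\end{enumerate}
If these conditions hold and $S'\ge S$ is a connected $\R$-diagonalizable group normalizing $F$, then every $S'F$ invariant and ergodic probability measure on $X$ is homogeneous as well.
\end{thm}

Condition (3) fails only on a finite union of proper subspaces of $\{\sum w_i=0\}$. It holds for simple $S$. Indeed, normalize the negative weight to be $-1$, so that the others are positive with sum $1$. Clearly no subsum vanishes, and a $2\times 2$ subtable containing $-1$ would give a relation $w_a=1+w_b+w_c>1$, which is impossible.

We record two special cases. The first extends the theorem of Shi and Weiss to all prime dimensions. The second concerns the flows attached to Diophantine approximation of $k\times l$ matrices, where \cite{es} covers $\min\{k,l\}=1$.

\begin{cor}\label{cor;prime}
Let $n$ be prime. Then Haar measure is the only $SF$ invariant probability measure on $X$ for every $F$ if and only if the weights of $S$ have no vanishing subsum.
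\end{cor}

\begin{cor}\label{cor;matrix}
Let $n=k+l$ and $a_t=\diag(e^{t/k}I_k,e^{-t/l}I_l)$. Then $(S,F)$ is rigid for every $F$ if and only if $\gcd(k,l)=1$ and there are no two distinct primes $p,q$ dividing $n$ such that $k$ and $l$ both belong to $p\Z_{\ge0}+q\Z_{\ge 0}$.
\end{cor}

For example, $(k,l)=(2,3)$ is rigid for every $F$, while $(5,7)$ is not, although it has no vanishing subsum.

When condition (3) fails, the answer depends on $F$. To state it, call an algebraic $\Q$-group \emph{admissible} if it is connected and has no nontrivial $\Q$-character. An \emph{obstruction} for $(S,F)$ is a triple $(g,\bH,\bL)$, where $g\in G$, $\bL$ is an admissible $\Q$-subgroup of $\SL_n$ and $\bH$ is a connected normal $\Q$-subgroup of $\bL$, such that
\[
g^{-1}Fg\subset\bH,\qquad g^{-1}Sg\subset \bL,
\]
and the adjoint action of $g^{-1}Sg$ on the Lie algebra of $\bL/\bH$ is nontrivial. A subalgebra $\cB$ of $\Mat_n(\R)$ is a \emph{block algebra} of type $(p,q,r)$, where $p,q,r\ge1$, if there is an identification
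\begin{equation}\label{eq;block}
\C^n=\bigoplus_{k=1}^r\C^p\otimes\C^q\quad\mbox{with}\quad \cB\otimes\C=\bigoplus_{k=1}^r I_p\otimes\Mat_q(\C).
\end{equation}

\begin{thm}\label{thm;pair}
\leavevmode
\begin{enumerate}
\item A pair $(S,F)$ is rigid if and only if it has no obstruction.
\item Suppose that $A$ has nonzero trace on every nonzero proper $SF$ invariant subspace of $\R^n$. Then $(S,F)$ is rigid if and only if there is no block algebra which is centralized by $F$, and normalized but not centralized by $S$.
\end{enumerate}
\end{thm}

The condition in (2) is one of real linear algebra. One would like such a condition for all pairs, but there is none: by the next theorem, the rigid pairs cannot be described by finitely many polynomial equations and inequalities, even when $SF$ is solvable.

\begin{thm}\label{thm;example}
For $n=16$ there are a group $S$ and unipotent groups $F_\theta$ $(\theta\in\R)$ normalized by $S$, whose Lie algebras have bases depending polynomially on $\theta$, such that $(S,F_\theta)$ is rigid for every transcendental $\theta$ and for no rational $\theta$.
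\end{thm}

That a nonhomogeneous measure produces an obstruction is a variant of the results of \cite{mt96,m95}. As in \cite{sw,es}, recurrence then restricts the invariant rational subspaces. At this point \cite{es} uses the theory of Tits to analyse a centralizer. We work instead with the associative algebra generated by $\bH$, whose tensor decomposition is what \eqref{eq;table} records. For the converse statements we realize every block algebra over $\Q$, and we show that every obstruction carries a nonhomogeneous measure. This measure is lifted from a quotient, as in earlier examples (see \cite{sw}). On the quotient it comes from a Cantor set of bounded orbits, built in the manner of Kleinbock and Margulis \cite{km}; see also \cite{gsw}. For diagonalizable groups of dimension at least two we prove only the sufficient condition in Theorem \ref{thm;main}.

\section{Irreducible subgroups over $\Q$}\label{sec;algebra}

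Here we relate block algebras to subgroups of $\SL_n$ acting irreducibly on $\Q^n$. Algebraic groups are written in boldface and identified with their complex points; see \cite{b} for the general theory. For a $\Q$-group $\bL$, we write $L$ for the identity component of the Lie group $\bL_\R$ and $\fl$ for its Lie algebra. A connected $\Q$-group is admissible if and only if its radical contains no nontrivial $\Q$-split torus. Hence connected normal $\Q$-subgroups of admissible groups are admissible.

\begin{lem}\label{lem;admissible}
Let $\bL\le\SL_n$ be a connected $\Q$-group which has determinant one on every invariant subspace of $\Q^n$. Then $\bL$ is admissible. This applies in particular if $\bL$ is irreducible on $\Q^n$.
\end{lem}

\begin{proof}
Let $\bT$ be a $\Q$-split torus in the radical of $\bL$. On a composition factor of $\Q^n$ the image of $\bL$ is reductive, so the image of $\bT$ is central. Its weight spaces are rational and invariant, so $\bT$ acts through a single character. Since the determinant is one, this character is trivial. Therefore $\bT$ is trivial.
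\end{proof}

\begin{prop}\label{prop;tensor}
Let $\bL\le \SL_n$ be a connected $\Q$-group which is irreducible on $\Q^n$. Let $\bH$ be a connected normal $\Q$-subgroup such that $\fh$ contains a nonzero nilpotent matrix, and let $\cB$ be the centralizer of $H$ in $\Mat_n(\R)$. Then:
\begin{enumerate}
\item $\cB$ is a block algebra of type $(p,q,r)$ with $p\ge 2$;
\item $\fl=\fh\oplus\fm$ for an ideal $\fm$ of $\fl$ contained in $\cB$;
\item the eigenvalues of any $\R$-diagonalizable element of $\fl$ have the form \eqref{eq;table} with these $p,q,r$.
\end{enumerate}
\end{prop}

\begin{proof}
The vectors fixed by the unipotent radical of $\bL$ form a nonzero invariant rational subspace. So $\bL$ is reductive, and so is $\bH$. Hence $\fh$ has a complementary ideal $\fm$ defined over $\Q$. We have $[\fh,\fm]=0$, which gives (2).

Let $\cA\subset\Mat_n(\Q)$ be the unital algebra generated by $\fh_\Q$. It is semisimple because $\bH$ is reductive. Its center $K$ commutes with $\fh$ and $\fm$, so $K$ is a field by Schur's lemma. Thus $\cA$ is central simple over $K$. Put $r=[K:\Q]$ and $p^2=\dim_K\cA$. The embeddings of $K$ into $\C$ split $\cA\otimes \C$ into $r$ copies of $\Mat_p(\C)$, and they split $\C^n$ into $r$ corresponding modules, each of dimension $n/r$. Therefore
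\[
\C^n=\bigoplus_{k=1}^r\C^p\otimes\C^q,\qquad \cA\otimes\C=\bigoplus_{k=1}^r\Mat_p(\C)\otimes I_q,
\]
where $q=n/pr$. Taking centralizers gives \eqref{eq;block}. As $\cA\otimes \C$ contains a nonzero nilpotent matrix, $p\ge2$.

By (2), an element of $\fl$ acts on the $k$-th summand as $A_k'\otimes I_q+I_p\otimes A_k''$. Its eigenvalues there are the sums of an eigenvalue of $A_k'$ and an eigenvalue of $A_k''$. Taking real parts gives (3).
\end{proof}

\begin{prop}\label{prop;model}
Suppose that a block algebra $\cB$ is centralized by $F$, and normalized but not centralized by $S$. Then $(S,F)$ has an obstruction.
\end{prop}

\begin{proof}
Let $(p,q,r)$ be the type of $\cB$. We first find a rational form. The algebra $\cB$ is a product of $r_1$ copies of $\Mat_q(\R)$, $r_2$ copies of $\Mat_{q/2}(\mathbb H)$ and $r_3$ copies of $\Mat_q(\C)$, where $r_1+r_2+2r_3=r$. Choose a number field $K$ with $r_1+r_2$ real places and $r_3$ complex places.

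If $r_2=0$, let $\cB_0=\Mat_q(K)$ act on the $q\times p$ matrices over $K$. If $r_2>0$, then $q$ is even. So is $p$, because the complexification of the module $\mathbb H^{q/2}$ is two copies of $\C^q$. In this case choose $c\in K$ which is negative at exactly $r_2$ real places, let $\mathbb D$ be the quaternion algebra $(-1,c)_K$, and let $\cB_0=\Mat_{q/2}(\mathbb D)$ act on the $\frac q2\times\frac p2$ matrices over $\mathbb D$.

In both cases the module has dimension $n$ over $\Q$, and we identify it with $\Q^n$. We have $\cB_0\otimes\R\cong\cB$, and every simple module of $\cB_0\otimes \C$ occurs $p$ times in $\C^n$. So the two resulting $\cB$-module structures on $\R^n$ are isomorphic, that is, $g^{-1}\cB g=\cB_0\otimes\R$ for some $g\in\GL_n(\R)$. After changing the sign of a basis vector of $\Q^n$ if necessary, and rescaling $g$, we have $g\in G$.

Let $\bL$ and $\bH$ be the identity components of the normalizer and of the centralizer of $\cB_0$ in $\SL_n$. They contain $g^{-1}Sg$ and $g^{-1}Fg$ respectively. The Lie algebra of $\bL$ contains all elements of trace zero in $\cB_0$ and in its centralizer. By \eqref{eq;block} these two algebras together generate $\mathrm{End}_K(\Q^n)$. Hence $\bL$ is irreducible on $\Q^n$, and it is admissible by Lemma \ref{lem;admissible}. Finally, all derivations of $\cB$ are inner, so $(\fl/\fh)\otimes\C\cong\mathfrak{sl}_q(\C)^r$. This Lie algebra has trivial center, and the image of $g^{-1}Ag$ in it is nonzero. So $(g,\bH,\bL)$ is an obstruction.
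\end{proof}

\section{measure rigidity}\label{sec;rigidity}

In this section we prove the assertions of homogeneity. We allow any connected $\R$-diagonalizable group $S'\ge S$ which normalizes $F$.

If $\bH\le\SL_n$ is admissible, then the orbit $H\Gamma/\Gamma$ is closed and carries a unique $H$ invariant probability measure $m_\bH$, by the theorem of Borel and Harish-Chandra (see \cite{b69}). We use Ratner's theorem \cite{r91} in the following arithmetic form; see \cite[Prop.~1.1]{bp} and \cite[Theorem 2]{t00}.

\begin{thm}\label{thm;ratner}
Every $F$ invariant and ergodic probability measure on $X$ equals $gm_\bH$ for some $g\in G$ and some admissible $\Q$-subgroup $\bH$ of $\SL_n$ with $g^{-1}Fg\subset H$.
\end{thm}

For $g\in G$ let $\bH_g$ and $\bL_g$ be the smallest $\Q$-subgroups of $\SL_n$ containing $g^{-1}Fg$ and $g^{-1}S'Fg$ respectively. Both are connected. The group $\bH_g$ is admissible, since characters are trivial on unipotent elements. For $s\in S'F$ and $\gamma\in\Gamma$ we have
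\begin{equation}\label{eq;equivariance}
\bH_{sg\gamma}=\gamma^{-1}\bH_g\gamma,\qquad \bL_{sg\gamma}=\gamma^{-1}\bL_g\gamma.
\end{equation}
There are countably many $\Q$-subgroups, and each of the conditions $\bH_g\subset \bH$ and $\bL_g\subset\bL$ is closed in $g$. So all maps defined below are Borel.

For $x=g\Gamma$ put $\nu_x=gm_{\bH_g}$, which is well defined by \eqref{eq;equivariance}. Every $F$ invariant probability measure $\mu$ satisfies
\begin{equation}\label{eq;decomposition}
\mu=\int_X\nu_x\dd\mu(x).
\end{equation}
It suffices to check this for ergodic $\mu$, say $\mu=gm_\bH$ as in Theorem \ref{thm;ratner}. For almost every $h\in H$ the $F$ orbit of $gh\Gamma$ is dense in $gH\Gamma/\Gamma$. It lies in the closed set $ghH_{gh}\Gamma/\Gamma$, and $\bH_{gh}\subset\bH$. Comparing dimensions we get $\bH_{gh}=\bH$, so $\nu_{gh\Gamma}=\mu$.

\begin{prop}\label{prop;structure}
Let $\mu$ be an $S'F$ invariant and ergodic probability measure on $X$. For $\mu$ almost every $g\Gamma$, the groups $\bH=\bH_g$ and $\bL=\bL_g$ have the following properties.
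\begin{enumerate}
\item $\bH$ is normal in $\bL$, and $\mu$ is invariant under $gHg^{-1}$.
\item $\bL$ has determinant one on every invariant subspace of $\Q^n$. In particular it is admissible.
\item $\mu(gL\Gamma/\Gamma)=1$.
\item If $g^{-1}S'g$ acts trivially on $\fl/\fh$, then $\mu$ is homogeneous.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a countable dense subgroup $S_0$ of $S'$.

(1) The formula $\phi(g\Gamma)=\Ad(g)\fh_g$ defines a map from $X$ to the space of subspaces of $\mathfrak{sl}_n(\R)$. By \eqref{eq;equivariance} it is $S'$ equivariant and $F$ invariant. For $s\in S_0$ the operator $\Ad(s)$ is diagonalizable with positive eigenvalues. So each of its forward orbits in a Grassmannian converges, and its recurrent points are fixed. By Poincar\'e recurrence, $\phi(x)$ is fixed by $S'$ for almost every $x$. For such $x=g\Gamma$ the normalizer of $\bH_g$ is a $\Q$-group containing $g^{-1}S'Fg$, so it contains $\bL_g$. By ergodicity $\phi$ is almost everywhere constant. Hence almost all $\nu_x$ are invariant under one and the same group $gH_gg^{-1}$, and by \eqref{eq;decomposition} so is $\mu$.

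(2) By Poincar\'e recurrence we may assume that $s^kg\Gamma$ does not tend to infinity as $k\to\infty$, for any $s\in S_0$. Let $W$ be an $\bL$ invariant rational subspace and let $\chi$ be the determinant on $W$. If $\chi$ is nontrivial on $g^{-1}S'g$, then $0<\chi(g^{-1}sg)<1$ for some $s\in S_0$. The covolume of $s^kg(W\cap\Z^n)$ in its span then tends to zero, and $s^kg\Gamma\to\infty$ by Mahler's criterion. This is excluded. So $\ker\chi$ contains $g^{-1}S'Fg$, and therefore equals $\bL$. Admissibility follows from Lemma \ref{lem;admissible}.

(3) By (2) and \eqref{eq;equivariance}, the map $g\Gamma\mapsto gm_{\bL_g}$ is defined almost everywhere. It is $S'F$ invariant, because $g^{-1}S'Fg\subset L_g$. So it is almost everywhere constant, and (3) follows since $g\Gamma$ lies in the support of $gm_{\bL_g}$.

(4) After a conjugation we may take $g=e$. The kernel of the action of $\bL$ on the Lie algebra of $\bL/\bH$ is a $\Q$-group containing $S'F$. So it equals $\bL$, and $[L,L]\subset H$. Let $\Gamma_L=\Gamma\cap L$. Then $H\Gamma_L$ is a closed normal subgroup of $L$, and $Q=L/H\Gamma_L$ is an abelian group of finite Haar measure, hence compact. The fibers of $L/\Gamma_L\to Q$ are $H$ orbits, each with a unique invariant probability measure. Thus an $H$ invariant measure on $L/\Gamma_L$ is determined by its image in $Q$.

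The image of $\mu$ is invariant and ergodic under translation by $S'$. So it is the Haar measure on a coset of the closure $Q'$ of the image of $S'$. It follows that $\mu$ is invariant under the preimage of $Q'$ in $L$, and is supported on one closed orbit of that group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}, sufficiency]
Assume condition (3) of the theorem. Let $\mu$ be $S'F$ invariant and ergodic, and take $g,\bH,\bL$ from Proposition \ref{prop;structure}. If $W$ were a nonzero proper $\bL$ invariant rational subspace, then $A$ would have trace zero on $gW$, giving a vanishing subsum. So $\bL$ is irreducible on $\Q^n$. As $F$ is nontrivial, Proposition \ref{prop;tensor} applies. The weights are not decomposable, so $q=1$. Then $\cB$ is commutative and $\fl/\fh\cong\fm$ is abelian. By Proposition \ref{prop;structure}(4), $\mu$ is homogeneous. This proves the last assertion of the theorem, and condition (1) is the case $S'=S$.
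\end{proof}

\section{nonhomogeneous measures}\label{sec;nonhom}

We now show that every obstruction is realized by a measure.

\begin{prop}\label{prop;lift}
If $(g,\bH,\bL)$ is an obstruction for $(S,F)$, then $gL\Gamma/\Gamma$ supports an $SF$ invariant and ergodic probability measure which is not homogeneous.
\end{prop}

We first treat two model cases. Let $\bM$ be a connected $\Q$-group of one of the following kinds:
\begin{enumerate}
\item[(a)] $\bM$ is $\Q$-simple and adjoint;
\item[(b)] $\bM=\bT\ltimes\bE$, where $\bT$ is a $\Q$-anisotropic torus and $\bE$ is a $\Q$-irreducible representation of $\bT$.
\end{enumerate}
Let $\Lambda\le M$ be an arithmetic lattice and $Y=M/\Lambda$. Let $\{b_t\}$ be a one parameter $\R$-diagonalizable subgroup of $M$ with nontrivial adjoint action.

\begin{lem}\label{lem;model}
There is a $\{b_t\}$ invariant and ergodic probability measure $\nu$ on $Y$ such that no connected Lie subgroup $P\ge\{b_t\}$ of $M$ preserves $\nu$ and has an orbit of full measure.
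\end{lem}

\begin{proof}
Let $U=\{u\in M: b_{-t}ub_t\to e\mbox{ as }t\to\infty\}$. This group is nontrivial because $M$ is unimodular. In case (a) put $N=M$ and let $Z\subset Y$ be a single point. In case (b) put $N=E$ and $Z=T\Lambda/\Lambda$; here $Y$ and $Z$ are compact. In both cases the Lie algebra of $N$ contains every eigenvector of $\Ad(b_1)$ with eigenvalue different from $1$.

Fix a right invariant Riemannian metric on $M$. It induces a metric on $Y$, and right invariant Riemannian distances $d_N$ and $d_U$ on $N$ and $U$. Let $N(\delta)$ be the closed $d_N$-ball of radius $\delta$ about $e$. The map $N\times Z\to Y$, $(h,z)\mapsto hz$, is a local diffeomorphism, and $Z$ is compact. So there is $\eps>0$ such that
\begin{equation}\label{eq;injective}
(h,z)\mapsto hz\quad\mbox{is injective on }N(4\eps)\times Z.
\end{equation}
Put $\Omega_c=N(c\eps)Z$. For $0\le c<c'$ the compact set $\Omega_c$ lies in the interior of $\Omega_{c'}$.

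\medskip
\emph{Step 1. If $B\subset U$ is open and nonempty, then for all large $t$ the set $b_tBy$ meets $\Omega_1$ for every $y\in\Omega_1$.}

In case (a), every noncompact simple factor of $M$ acts ergodically on $Y$, since $\bM$ is $\Q$-simple. Hence $\{b_t\}$ is mixing by the Howe--Moore theorem \cite{hm}. Let $Q$ be the parabolic subgroup of elements $h$ for which $\{b_thb_{-t}:t\ge0\}$ is bounded. Choose an open identity neighborhood $Q_0$ in $Q$ with $b_tQ_0b_{-t}\subset N(\eps/2)$ for all $t\ge0$. The set $Q_0B$ is open in $M$. So it contains $OV$ for some nonempty open set $O$ and some symmetric open identity neighborhood $V$. Cover $\Omega_1$ by finitely many sets $Vy_j$. By mixing, for large $t$ each $b_tOy_j$ meets $\Omega_{1/2}$. If $y\in Vy_j$, then $Oy_j\subset Q_0By$, so $b_thuy\in\Omega_{1/2}$ for some $h\in Q_0$ and $u\in B$. Then $b_tuy\in N(\eps/2)\Omega_{1/2}\subset\Omega_1$.

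In case (b), $U$ is a subspace of $E$. It is invariant under $\bT_\R$ and normal in $M$, because $\bT$ is commutative. The smallest rational subspace containing $U$ is invariant under the Zariski dense subgroup $\bT_\Q$ of $\bT$, so it equals $E$. By Kronecker's theorem $U(\Lambda\cap E)$ is dense in $E$. Hence for $y=h\Lambda$ the orbit $Uy=hU\Lambda/\Lambda$ is dense in $Ey$. As $Ey$ meets $Z$, the orbit $Uy$ meets the interior of $\Omega_1$. Since $Y$ is compact, there is a compact set $C\subset U$ such that $Cy$ meets $\Omega_1$ for every $y\in Y$. For large $t$ the set $b_tBb_{-t}$ contains a translate $Cu$ of $C$, and then $b_tBy\supset Cub_ty$ meets $\Omega_1$.

\medskip
\emph{Step 2. For some $t_0>0$, the map $b=b_{t_0}$ has an invariant and ergodic probability measure $\nu_0$ of positive entropy supported in $\Omega_3$.}

Let
\[
B_0=\{u\in U:d_U(u,e)<\eps/4\},\quad B_1=\{u\in U:3\eps/4<d_U(u,e)<\eps\}.
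\]
Choose $t_0$ so large that Step 1 applies to both sets and that $u\mapsto b^{-1}ub$ contracts $d_U$ by a factor of at least $10$. Fix $y_0\in\Omega_1$. For a sequence $\omega=(\omega_k)_{k\ge0}$ of zeros and ones, choose inductively $u_k\in B_{\omega_k}$, depending only on $\omega_0,\ldots,\omega_k$, such that $y_{k+1}=bu_ky_k\in\Omega_1$. The limit
\[
v_k=\lim_{j\to\infty}(b^{-j}u_{k+j}b^j)\cdots(b^{-1}u_{k+1}b)u_k
\]
exists, and $d_U(v_k,u_k)\le\eps/9$. We have $bv_ky_k=v_{k+1}y_{k+1}$. So the point $x_\omega=v_0y_0$ satisfies $b^kx_\omega=v_ky_k\in\Omega_3$ for all $k\ge0$.

Suppose that $\omega$ and $\omega'$ first differ at the index $k$. Then $y_k=y_k'$ and $d_U(v_k,v_k')\ge\eps/2-2\eps/9>\eps/4$. By \eqref{eq;injective} and compactness, the distance between $b^kx_\omega$ and $b^kx_{\omega'}$ is at least a constant $\delta>0$ independent of $\omega,\omega'$ and $k$. Thus $b$ has topological entropy at least $\log2$ on the compact forward invariant set $\bigcap_{k\ge0}b^{-k}\Omega_3$. The variational principle gives $\nu_0$.

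\medskip
\emph{Step 3.} The measure $\nu=t_0^{-1}\int_0^{t_0}b_t\nu_0\dd t$ is $\{b_t\}$ invariant and ergodic. Suppose that a connected Lie subgroup $P\ge\{b_t\}$ preserves $\nu$ and that $\nu(Py)=1$. The Lie algebra of $P$ is spanned by eigenvectors of $\Ad(b)$.

Assume first that one of them, $\xi$, has eigenvalue different from $1$. The compact $b$ invariant set $D=\bigcap_{k\in\Z}b^k\Omega_{7/2}$ contains $b_t\supp\nu_0$ for small $t$, so $\nu(D)>0$. By Mautner's lemma, the indicator function of $D$ in $L^2(\nu)$ is fixed by $\exp(\R\xi)$. Hence the support of $\nu|_D$ contains a whole orbit $\exp(\R\xi)hz$, where $h\in N(7\eps/2)$ and $z\in Z$. Since $\xi$ is nilpotent, the curve $\exp(\R\xi)h$ is unbounded in $N$, so it passes through $N(4\eps)\setminus N(7\eps/2)$. By \eqref{eq;injective} the orbit leaves $\Omega_{7/2}$, a contradiction.

So $P$ commutes with $b$. The set $Py$ is $\{b_t\}$ invariant, hence $\nu_0(Py)=1$. For any $\delta>0$ it is covered by countably many sets $P_\delta y_i$, where $P_\delta$ is the set of elements of $P$ within distance $\delta$ of $e$. Every image $b^kP_\delta y_i=P_\delta b^ky_i$ has diameter at most $2\delta$. So a set of $\nu_0$-measure greater than $1/2$ is covered by a number of Bowen balls of radius $3\delta$ which does not depend on their length. By Katok's entropy formula \cite[Theorem 1.1]{k80}, $\nu_0$ has zero entropy. This contradicts Step 2.
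\end{proof}

\begin{proof}[Proof of Proposition \ref{prop;lift}]
After a conjugation we may take $g=e$. We claim that, possibly after shrinking $\bL$, there is a surjective $\Q$-morphism $\pi:\bL\to\bM$ with $\bH\subset\ker\pi$, where $\bM$ is of kind (a) or (b) and $b_t=\pi(a_t)$ has nontrivial adjoint action.

Let $\bR$ be the preimage in $\bL$ of the radical of $\bL/\bH$. If $S\not\subset\bR$, take for $\bM$ a $\Q$-simple factor of the adjoint group of $\bL/\bR$ in which $S$ has nontrivial image. Suppose that $S\subset\bR$. Then $S$ acts trivially on $\fl/\fr$, and hence nontrivially on $\fr/\fh$. Since $\bR$ is admissible, we may replace $\bL$ by $\bR$. Now $\bL/\bH=\bT\ltimes\bW$, where $\bT$ is a $\Q$-anisotropic torus and $\bW$ is unipotent. The group $S$ acts diagonalizably and nontrivially on the Lie algebra of $\bW$, so it acts nontrivially on $\bW/[\bW,\bW]$. This vector group is a direct sum of $\Q$-irreducible representations of $\bT$. Choose one, $\bE$, on which $S$ acts nontrivially, and let $\bM=\bT\ltimes\bE$. The claim follows.

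Let $\Gamma_L=\Gamma\cap L$. Then $\pi(L)=M$, and $\Lambda=\pi(\Gamma_L)$ is an arithmetic lattice in $M$ (see \cite{b69}). The fibers of $L/\Gamma_L\to M/\Lambda$ are the orbits of $L_0=L\cap\ker\pi$. The identity component of $\ker\pi$ is admissible, so each fiber carries a unique $L_0$ invariant probability measure, and $L$ permutes these measures. Integrate them against the measure $\nu$ of Lemma \ref{lem;model}. As $F\subset L_0$, the result is an $SF$ invariant probability measure on $L/\Gamma_L\subset X$. Since $\nu$ is ergodic, almost every $SF$ ergodic component projects to $\nu$. Let $\mu$ be such a component.

Suppose that $\mu$ is homogeneous, and let $P$ be the identity component of its stabilizer in $G$. Then $SF\subset P$. Countably many $P$ orbits carry $\mu$, so by ergodicity one orbit $Pl\Gamma/\Gamma$ has full measure. It lies in $\supp\mu$, so we may take $l\in L$, and $Pl\subset L\Gamma$. Since $P$ is connected and $\Gamma$ is countable, $P\subset L$. Then $\pi(P)$ contains $\{b_t\}$, preserves $\nu$ and has an orbit of full measure. This contradicts the choice of $\nu$.
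\end{proof}

\section{criteria for rigidity}\label{sec;criteria}

We combine the two preceding sections to obtain Theorems \ref{thm;main} and \ref{thm;pair} and the corollaries.

\begin{proof}[Proof of Theorem \ref{thm;pair}]
If there is an obstruction, the pair is not rigid by Proposition \ref{prop;lift}. By Proposition \ref{prop;model}, the same is true if there is a block algebra as in (2).

Conversely, let $\mu$ be an $SF$ invariant and ergodic probability measure which is not homogeneous. Proposition \ref{prop;structure} with $S'=S$ gives an obstruction $(g,\bH,\bL)$, which proves (1). Under the hypothesis of (2), Proposition \ref{prop;structure}(2) shows that $\bL$ is irreducible on $\Q^n$. Let $\cB$ and $\fm$ be as in Proposition \ref{prop;tensor}. The block algebra $g\cB g^{-1}$ is centralized by $F$ and normalized by $S$. It is not centralized by $S$, because $g^{-1}Sg$ acts nontrivially on $\fl/\fh\cong\fm\subset\cB$.
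\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}, necessity]
We have proved that (3) implies (1), and (1) contains (2). Assume that (3) fails. After a conjugation we may take $A$ diagonal, with the weights in any order we like.

Suppose first that $w_1+\cdots+w_k=0$ with $1\le k<n$. Let $\bH$ be the group of block upper triangular matrices with diagonal blocks $I_k$ and $I_{n-k}$, and let $\bL=(\SL_k\times\SL_{n-k})\ltimes\bH$. The weights are not all equal, so $w_i\ne w_j$ for some $i\le k<j$. The group $F=\exp(\R E_{ij})$, where $E_{ij}$ is the matrix unit, is normalized but not centralized by $S$. Since $A$ has nonzero image in the semisimple Lie algebra $\fl/\fh$, the triple $(e,\bH,\bL)$ is an obstruction. By Proposition \ref{prop;lift}, (2) fails.

Suppose now that the weights have no vanishing subsum and have the form \eqref{eq;table}. Write $\R^n=\bigoplus_{k=1}^r\R^p\otimes\R^q$ so that
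\[
A=\bigoplus_{k=1}^r\big(\diag(\alpha_{k1},\ldots,\alpha_{kp})\otimes I_q+I_p\otimes\diag(\beta_{k1},\ldots,\beta_{kq})\big).
\]
If $\beta_{kj}$ were independent of $j$ for every $k$, the weights with $j=1$ would form a vanishing subsum. So $S$ normalizes, but does not centralize, the block algebra $\cB=\bigoplus_kI_p\otimes\Mat_q(\R)$. For the same reason $\alpha_{ki}\neq\alpha_{ki'}$ for some $k,i,i'$. Let $F$ be the one parameter group generated by $E_{ii'}\otimes I_q$ in the $k$-th summand. It centralizes $\cB$, and it is normalized but not centralized by $S$. By Propositions \ref{prop;model} and \ref{prop;lift}, (2) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor;prime}]
A vanishing subsum gives a nonhomogeneous measure by Theorem \ref{thm;main}. Assume that there is none, and let $\mu$ be $SF$ invariant and ergodic. Take $g,\bH,\bL$ from Proposition \ref{prop;structure}; we may assume $g=e$. As in \S\ref{sec;rigidity}, Proposition \ref{prop;tensor} applies. Since $n$ is prime, $p=n$ and $q=r=1$. So $\bH$ is irreducible on $\C^n$, hence semisimple, and $\fm=0$. In particular $S\subset\bH$.

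Let $\bT$ be a maximal torus of $\bH$ containing $S$. Each orbit of the Weyl group on the weights of $\bT$ in $\C^n$ has sum zero. As $S$ has no vanishing subsum, there are $n$ distinct weights and they form one orbit. Since $n$ is prime, some element of the Weyl group permutes them cyclically. Their $\Q$-span is then a nonzero quotient module of the field $\Q[x]/(1+x+\cdots+x^{n-1})$, so it has dimension $n-1$. Thus $\bT$ is a maximal torus of $\SL_n$.

In a basis of weight vectors, $\fh\otimes\C$ is spanned by the diagonal matrices of trace zero and some of the $E_{ij}$. The relation ``$i=j$ or $E_{ij}\in\fh\otimes\C$'' is transitive, and by irreducibility it holds for all $i,j$. So $H=G$ and $\mu$ is Haar measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor;matrix}]
A vanishing subsum exists if and only if $\gcd(k,l)>1$. So let $\gcd(k,l)=1$.

Suppose that the weights are decomposable. By cutting the tables into smaller ones we may take $p$ and $q$ prime. A table in which neither $\alpha$ nor $\beta$ is constant has at least three distinct entries. Hence in each table the numbers of positive and of negative entries are both divisible by $p$ or both divisible by $q$. It follows that $k,l\in p\Z_{\ge0}+q\Z_{\ge0}$, and $p\neq q$ because $\gcd(k,l)=1$.

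Conversely, let $p\ne q$ be primes dividing $n$ with $k,l\in p\Z_{\ge0}+q\Z_{\ge0}$, and put $r=n/pq$. An integer prime to $pq$ is uniquely of the form $ap+bq+cpq$ with $0<a<q$, $0<b<p$ and $c\in\Z$. It lies in $p\Z_{\ge0}+q\Z_{\ge0}$ if and only if $c\ge0$. Write $k$ in this form. Then
\[
l=(q-a)p+(p-b)q+(r-c-2)pq,
\]
so $c\ge0$ and $r-c-2\ge0$. Take one table with $a$ positive and $q-a$ negative columns, one with $b$ positive and $p-b$ negative rows, $c$ positive tables and $r-c-2$ negative tables. This shows that the weights are decomposable. Now apply Theorem \ref{thm;main}.
\end{proof}

\section{an arithmetic example}\label{sec;example}

It remains to prove Theorem \ref{thm;example}. Let $V_2$ and $V_4$ be the irreducible representations of $\mathfrak{sl}_2$ of dimensions $2$ and $4$, with their usual $\Q$-structures, and let $\rho$ denote the action on $V_4$. The module $\Hom(V_4,V_2)$ is the sum of two irreducible modules, of dimensions $3$ and $5$. Each has a nonzero invariant symmetric bilinear form defined over $\Q$. Extend these forms by zero to forms $\psi_1,\psi_2$ on $\Hom(V_4,V_2)$. Define an equivariant map $\phi_\theta:\Hom(V_4,V_2)\to\Hom(V_2,V_4)$ by
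\[
\operatorname{tr}\big(x\,\phi_\theta(x')\big)=\psi_1(x,x')+\theta\psi_2(x,x').
\]
Let $\fk_\theta$ be the space of all endomorphisms of $\R^8=V_2\oplus V_4\oplus V_2$ of the form
\begin{equation}\label{eq;k}
\begin{pmatrix}z&x&y\\0&\rho(z)&\phi_\theta(x)\\0&0&z\end{pmatrix},\qquad y,z\in\mathfrak{sl}_2,\quad x\in\Hom(V_4,V_2).
\end{equation}
Since $\psi_1$ and $\psi_2$ are symmetric, $x\phi_\theta(x')-x'\phi_\theta(x)$ has trace zero. So $\fk_\theta$ is a Lie algebra. The same definition makes sense over $\C$ for complex $\theta$. Let $J$ be the matrix whose only nonzero block is $I_2$ in the upper right corner, and let $\Delta=\diag(3I_2,2I_4,I_2)$. Then $J$ centralizes $\fk_\theta$, $\Delta$ normalizes $\fk_\theta$, and $[\Delta,J]=2J$.

We work in $\R^{16}=\R^8\oplus\R^8$. Let $\fs\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ be the block diagonal part of $\fk_\theta\oplus\fk_\theta$, and let $A_2\in\fs$ be given by $z=\diag(1,-1)$ in both summands. Put
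\[
J_1=J\oplus0,\quad J_2=0\oplus J,\quad A_1=\Delta\oplus(-\Delta),\quad A=A_1+\sqrt2A_2.
\]
Let $F_\theta$ be the unipotent group whose Lie algebra consists of the elements of $\fk_\theta\oplus\fk_\theta$ in which both entries $z$ are strictly upper triangular. It is normalized by $S=\exp(\R A)$.

\begin{proof}[Proof of Theorem \ref{thm;example}]
Let $\theta$ be rational, so that $\fk_\theta$ is the Lie algebra of a connected $\Q$-group. Let $K$ be a real quadratic field. Identify $\Q^{16}$ with $K^8$, and $K^8\otimes\R$ with $\R^8\oplus\R^8$ by the two embeddings of $K$. Let $\bH$ be the restriction of scalars from $K$ to $\Q$ of the group with Lie algebra $\fk_\theta$. Let $\bL$ be the $\Q$-group generated by $\bH$, by $\exp(KJ)$, and by the torus of matrices $\diag(c^3I_2,c^2I_4,cI_2)$ with $c$ of norm one. This torus is anisotropic, so $\bL$ is admissible. In the real coordinates above,
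\[
\fh=\fk_\theta\oplus\fk_\theta,\qquad \fl=\fh+\R J_1+\R J_2+\R A_1,
\]
and $[A,J_1]=2J_1$. The change of coordinates can be normalized to lie in $G$, as in Proposition \ref{prop;model}. We obtain an obstruction, so $(S,F_\theta)$ is not rigid.

Now let $\theta$ be transcendental, and suppose that $(g,\bH,\bL)$ is an obstruction. From here on all Lie algebras are complexified. Put $\fh'=\Ad(g)\fh$ and $\fl'=\Ad(g)\fl$.

\medskip
\emph{Step 1. We have $\fk_\theta\oplus\fk_\theta\subset\fh'$ and $A_1\in\fl'$.}

Let $v$ span the top exterior power of $\fh'$. Since $\bL$ is admissible, $v$ is fixed by $SF_\theta$. The operators $A_1$ and $A_2$ commute and have integer eigenvalues, so both annihilate $v$. The vector $v$ is also annihilated by the strictly upper triangular elements of $\fs$. So it is a sum of highest weight vectors for $\fs$, whose weights $(m_1,m_2)$ satisfy $m_1,m_2\ge0$ and $m_1+m_2=0$. Hence $\fs$ annihilates $v$, that is, $\fs$ normalizes $\fh'$. The ideal $\fs\cap\fh'$ of $\fs$ meets both simple factors, so $\fs\subset\fh'$. Both assertions follow.

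\medskip
\emph{Step 2. We have $J_1,J_2\in\fh'$.}

Let $\fr=\C A_1+\fs$, and let $\bC$ be its centralizer in $\SL_{16}$. The six blocks of $\C^{16}$ are pairwise nonisomorphic irreducible $\fr$-modules, so $\bC$ acts on each by scalars. Consider the variety
\[
\bY=\{h\in\SL_{16}:\Ad(h^{-1})\fr\subset\fl\}.
\]
It is defined over $\Q$, contains $g$, and is a union of double cosets $\bC h\bL$. We use a tangent space argument of Richardson \cite{ri}. A tangent vector $\eta h$ to $\bY$ at $h$ satisfies $[\eta,\fr]\subset\Ad(h)\fl$. Since $\fr$ acts completely reducibly on $\mathfrak{sl}_{16}$, this gives $\eta\in\operatorname{Lie}(\bC)+\Ad(h)\fl$. So every double coset is open in $\bY$, and there are only finitely many.

The automorphisms of the field $\C$ preserve $\bY$, and they send $\theta$ to infinitely many values. So there are two of them which differ on $\theta$ and send $g$ into the same double coset. Composing with the inverse of one, we get an automorphism $\tau$ with $\theta'=\tau(\theta)\neq\theta$ and $g\in c\,\tau(g)\bL$ for some $c\in\bC$. As $\fh$ is defined over $\Q$ and normalized by $\bL$,
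\[
\fh'=\Ad(c)\,\tau(\fh')\supset\Ad(c)(\fk_{\theta'}\oplus\fk_{\theta'}).
\]
Fix one of the two summands $\C^8$. There is a constant $\lambda\ne0$ such that, for every $x'$, the algebra $\fh'$ contains the matrix supported on this summand whose only nonzero blocks are $x'$ and $\lambda\phi_{\theta'}(x')$, just above the diagonal. Take its bracket with the element \eqref{eq;k} having $y=z=0$. The result is concentrated in the upper right block, and up to sign that block has trace
\[
(\lambda-1)\psi_1(x,x')+(\lambda\theta'-\theta)\psi_2(x,x').
\]
Since $\theta'\neq\theta$, this does not vanish identically. The upper right blocks of trace zero already lie in $\fh'$, so Step 2 follows.

\medskip
\emph{Step 3.} Write $\fl'=\fh'\oplus\fm$ as $\fr$-modules. Then $[\fs,\fm]\subset\fh'\cap\fm=0$. By the definition of an obstruction, $\fm$ contains an eigenvector $\eta$ of $\operatorname{ad}A_1$ with nonzero eigenvalue. The centralizer of $\fs$ in $\Mat_{16}(\C)$ is spanned by the six block projections, by $J_1,J_2$, and by their transposes $J_1^*,J_2^*$. So $\eta$ is a linear combination of $J_1$ and $J_2^*$, or of $J_2$ and $J_1^*$. The two cases are symmetric, so let $\eta=\lambda_1J_1+\lambda_2J_2^*$. Since $\fh'$ is an ideal of $\fl'$ containing $J_2$, it contains
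\[
[\eta,[\eta,J_2]]=-2\lambda_2^2J_2^*.
\]
It also contains $J_1$, so $\eta\in\fh'$, a contradiction. Thus there is no obstruction, and $(S,F_\theta)$ is rigid by Theorem \ref{thm;pair}.
\end{proof}

\end{document}
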